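\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\codim}{codim}

\title{Large Symmetric Groups Do Not Yield Fast Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
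We show that the group-theoretic method of Cohn and Umans gives no nontrivial bound on the matrix multiplication exponent $\omega$ in any symmetric or alternating group of degree at least $1000$. Such a barrier was known for constructions from three Young subgroups [Blasiak, Church, Cohn, Grochow, Umans 2017], and the general case was left open. Together with the barrier for groups of Lie type, our result implies that no family of nonabelian finite simple groups can prove $\omega=2$.

The main step is to show that the largest multiplicative matching in the symmetric group of degree $n$ has size
$$n!\cdot e^{-\Theta(n)}.$$
We transfer slice rank bounds from an arbitrary subgroup, where earlier work needed a normal one, using shared blocks and sequential compatibility conditions that resemble those of the asymmetric laser method [Alman, Duan, Vassilevska Williams, Xu, Xu, Zhou SODA 2025]. The same argument gives a polynomial triangle removal lemma in powers of any fixed finite simple group.
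\end{abstract}

\section{Introduction}

The exponent $\omega$ is the infimum of the numbers $w$ for which two $n\times n$ complex matrices can be multiplied with $O(n^w)$ operations. Strassen \cite{Str69} proved $\omega<2.81$ in 1969, and a recent preprint gives $\omega\le 9/4$ \cite{Ope26}. One of the best known proposals for reaching $\omega=2$ is due to Cohn and Umans \cite{CU03} and was extended by Cohn, Kleinberg, Szegedy and Umans \cite{CKSU05}. It embeds matrix products into the group algebra of a finite group $G$ and then applies the Fourier transform. We write $\omega(G)\in[2,3]$ for the best bound that this method can give in $G$ (Definition~\ref{def:omegaG}).

Symmetric groups have been candidates from the start. They were the first family in which embeddings of nearly the largest conceivable size were found \cite{CU03}. Since then, several other families have been shown to be unable to prove $\omega=2$: abelian groups of bounded exponent \cite{capsets}, many nilpotent groups \cite{BCCGU17}, powers of a fixed group \cite{Saw18}, and finite groups of Lie type \cite{BCGPU23}. For the symmetric group $\Sym(n)$, Blasiak, Church, Cohn, Grochow and Umans \cite{BCCGU17} ruled out embeddings given by three Young subgroups and left general embeddings open. After \cite{BCGPU23}, the alternating groups $\Alt(n)$ were the one remaining infinite family of nonabelian finite simple groups.

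Our main result settles this problem, for arbitrary subsets and also for simultaneous embeddings.

\begin{theorem}\label{thm:main}
Let $G$ be a direct product of one or more groups of the form $\Sym(n)$ or $\Alt(n)$. If every factor has $n\ge1000$, then $\omega(G)=3$. If every factor has $n\ge3$, then $\omega(G)\ge2.05$.
\end{theorem}

\begin{corollary}\label{cor:simple}
There is an $\eps_0>0$ such that $\omega(G)\ge2+\eps_0$ for every nonabelian finite simple group $G$.
\end{corollary}

A \emph{matching} in $G$, also called a tricolored product-free set, is a list of triples $(x_i,y_i,z_i)\in G^3$ such that $x_iy_jz_k=1$ if and only if $i=j=k$. Let $M(G)$ be the largest size of a matching. Theorem~\ref{thm:main} comes from the following bound, in which $\sr_\F$ denotes slice rank and, for a prime $p$,
\[
\gamma_p:=\frac1p\,\min_{0<t\le1}\frac{1+t+\dots+t^{p-1}}{t^{(p-1)/3}}<0.945 .
\]

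\begin{theorem}\label{thm:subgroup}
For every finite group $G$, every subgroup $H\le G$ and every field $\F$,
\[
M(G)\le 2\,[G:H]\,\sr_\F(H).
\]
Moreover, if $G$ has a subgroup isomorphic to $\Z_p^m$, then $M(G)\le\gamma_p^m\,|G|$.
\end{theorem}

\begin{corollary}\label{cor:sym}
For all large $n$, we have $0.27^n\,n!\le M(\Alt(n))\le M(\Sym(n))\le0.973^n\,n!$.
\end{corollary}

The upper bound is the new part; the lower bound follows from the construction in \cite{CU03}. Table~\ref{tab:results} compares our results with earlier work.

Our argument needs uniqueness of solutions in only one of the three coordinates, and this lets us apply it to the triangle removal lemma for groups \cite{Gre05,KSV09}. The general bound in that lemma is of tower type \cite{Fox11}. Fox and Lov\'asz \cite{FL17} proved a polynomial bound in $\Z_p^n$. The next theorem covers the powers of every finite simple group and of every symmetric group.

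\begin{theorem}\label{thm:removal}
Let $p$ be a prime and let $G$ be a finite group generated by elements of order $p$. There is a constant $C$, depending only on $G$, such that the following holds for all $n\ge1$ and $0<\eps<1$, with $N=|G|^n$. If $X,Y,Z\subseteq G^n$ and $xyz=1$ has fewer than $\eps^CN^2$ solutions in $X\times Y\times Z$, then all of them can be destroyed by deleting fewer than $\eps N$ elements from each set.
\end{theorem}

\begin{table}[ht]
\centering
\caption{Our results and the closest earlier results known to us.}\label{tab:results}
\begin{tabular}{|l|l|l|}
\hline
Quantity & This paper & Earlier work\\
\hline
$\omega(\Sym(n))$, $n$ large & $=3$ & three Young subgroups only \cite{BCCGU17}\\
$\omega(G)$, $G$ nonabelian simple & $\ge2+\eps_0$ & groups of Lie type \cite{BCGPU23}\\
$M(G)/|G|$ when $\Z_p^m\le G$ & $\le\gamma_p^m$ & normal subgroups \cite{BCCGU17}\\
$M(G^n)/|G|^n$, $G\ne1$ & $\le0.945^n$ & $\le\delta^n$ with $\delta=\delta(G)<1$ \cite{Saw18}\\
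Removal in $G^n$, $G$ simple & polynomial & polynomial for $G=\Z_p$ \cite{FL17}\\
\hline
\end{tabular}
\end{table}

\section{Technical Overview}

We first explain why the problem reduces to matchings, what stopped the earlier arguments, and what we take from the laser method. Formal definitions are in Section~\ref{sec:prelim}.

\subsection{The Group-Theoretic Method and Matchings}

An embedding of the $L\times L$ matrix product into $G$ requires $L^2\le|G|$. If $G$ has $k(G)$ conjugacy classes, the embedding is useful only when $L^2\ge|G|/k(G)$. The group $\Sym(n)$ has $e^{\Theta(\sqrt n)}$ classes, and an embedding yields a matching of size nearly $L^2$. It therefore suffices to show that matchings in $\Sym(n)$ have density $e^{-\Omega(n)}$. This reduction goes back to \cite{capsets,BCCGU17}.

Quasirandomness \cite{Gow08} bounds the density of a matching by $O(d^{-1/3})$, where $d$ is the least degree of a nontrivial irreducible representation (see \cite{Pra22}). A saving of this order is enough for groups of Lie type \cite{BCGPU23}. For large alternating groups $d=n-1$, and the saving is far too small.

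\subsection{The Polynomial Method and Normal Subgroups}

The polynomial method \cite{CLP17,EG17,capsets} gives an exponential saving in $\Z_p^m$. If $H$ is normal in $G$, a saving in slice rank passes from $H$ to $G$ \cite{BCCGU17}. The proof partitions the $X$-, $Y$- and $Z$-variables identically, into cosets of $H$, and uses that a product of two cosets is a coset.

The group $\Sym(n)$ contains $\Z_3^{\lfloor n/3\rfloor}$, which has exactly the saving we want. But this subgroup is not normal, so the three dimensions cannot be partitioned in this way.

\subsection{Asymmetry and Shared Blocks}

The laser method also partitions variables into blocks. Duan, Wu and Zhou \cite{DWZ23} observed that a triple of blocks may use only a small part of each block, so that reserving a whole block for one triple is wasteful. They called this waste \emph{combination loss}. Alman, Duan, Vassilevska Williams, Xu, Xu and Zhou \cite{ADVXXZ25} recover more of it by treating all three dimensions differently. They impose uniqueness first in the $X$-dimension, use it to decide what is compatible in the $Y$-dimension, and then pass to the $Z$-dimension. Large $Y$- and $Z$-blocks may be shared by many triples, as long as their small pieces are not.

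We borrow the idea of imposing uniqueness in the $X$-dimension, and our way of organizing blocks and of counting resembles theirs. We prove an upper bound, so we do not invoke the theorems of \cite{ADVXXZ25} or their hashing step.

\subsection{Our Contributions: Arbitrary Subgroups}

Let $H\le G$ have index $r$, and let $g,g',g''$ range over left coset representatives. Consider the block triples
\[
\bigl(\,gHg'^{-1},\ \ g'Hg''^{-1},\ \ g''Hg^{-1}\,\bigr).
\]
The three blocks are now right cosets of different conjugates of $H$. The $X$-block decides which conjugate is compatible in the $Y$-dimension, and the two blocks together determine the $Z$-block. Inside each triple, the equation $xyz=1$ is a copy of the same equation in $H$.

There are $r^3$ block triples, and every solution of $xyz=1$ lies in $r$ of them. Bounding a matching separately in each triple gives $r\,M(G)\le r^3\sr_\F(H)$, which is too weak by a factor of $r$. This factor is a combination loss. There are only $r^2$ blocks in each dimension, and we have paid for each block once in each of the $r$ triples that share it.

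To pay only once, we mark a few elements of every block as \emph{holes}, in a way that depends on that block alone. We show that in every block triple, at least half of the matched solutions contain a hole. Although a block lies in many triples, each of its elements lies in at most one matched solution, so each hole is charged at most once. This gives $r\,M(G)\le2r^2\sr_\F(H)$.

\subsection{Limitations of the Argument}

We bound matchings in $\Sym(n)$, and do not bound the slice rank of $\Sym(n)$ itself. Our barrier is effective when $G$ contains some $\Z_p^m$ with $m=\Omega(\log k(G))$. It does not exclude $\omega=2$ from abelian groups of growing exponent, from their wreath products with symmetric groups, or from large powers of $\mathrm{PSL}_2(p)$ with $p$ growing. We also do not determine the base of the exponential in Corollary~\ref{cor:sym}.

\section{Preliminaries}\label{sec:prelim}

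All groups are finite. A \emph{solution} is a triple $(x,y,z)$ of elements of a group with $xyz=1$. Taking products of matchings shows that $M(G^r)\ge M(G)^r$. Clearly $M(H)\le M(G)$ for $H\le G$.

\subsection{Slice Rank}

We use the dual description of slice rank; see \cite{ST16,Pet16}.

\begin{definition}[Slice Rank]
For a group $H$ and a field $\F$, let $\sr_\F(H)$ be the minimum of $\sum_{j=1}^3\codim P_j$ over subspaces $P_1,P_2,P_3\subseteq\F^H$ such that
\begin{equation}\label{eq:vanish}
\sum_{abc=1}f_1(a)f_2(b)f_3(c)=0\qquad\text{for all } f_1\in P_1,\ f_2\in P_2,\ f_3\in P_3 .
\end{equation}
\end{definition}

\begin{lemma}[\cite{EG17,capsets}]\label{lem:slice}
$\sr_{\F_p}(\Z_p^m)\le3(\gamma_p\,p)^m$.
\end{lemma}

\begin{proof}
Let each $P_j$ be spanned by the monomials with exponents at most $p-1$ and total degree less than $2(p-1)m/3$. Then $f_1(a)f_2(b)f_3(-a-b)$ has degree less than $2(p-1)m$ in $2m$ variables. Each of its monomials has a variable of exponent less than $p-1$, and so sums to zero. The map $e\mapsto p-1-e$ on exponents shows that $\codim P_j$ is the number of exponent vectors with sum at most $(p-1)m/3$. For $0<t\le1$, this number is at most $(1+t+\dots+t^{p-1})^mt^{-(p-1)m/3}$.
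\end{proof}

We have $\gamma_2=3/2^{5/3}<0.945$. For $0<s\le1$, convexity shows that the average of $s^{e/(p-1)}$ over $e=0,\dots,p-1$ is at most $(1+s)/2$. Taking $t=s^{1/(p-1)}$ gives $\gamma_p\le\gamma_2$ for every $p$. For $p=3$, the choice $t=0.593$ gives
\begin{equation}\label{eq:gamma3}
\gamma_3<0.9184,\qquad \ln(1/\gamma_3)>0.085 .
\end{equation}

\subsection{The Simultaneous Triple Product Property}

\begin{definition}[STPP \cite{CKSU05}]
A finite family $(S_i,T_i,U_i)_{i\in I}$ of triples of nonempty subsets of $G$ is an \emph{STPP family} if, for all $s\in S_i$, $t\in T_i$, $t'\in T_j$, $u\in U_j$, $u'\in U_k$ and $s'\in S_k$,
\[
(s^{-1}t)(t'^{-1}u)(u'^{-1}s')=1\quad\Longrightarrow\quad i=j=k,\ \ s=s',\ \ t=t',\ \ u=u' .
\]
We write $v_i:=|S_i||T_i||U_i|$.
\end{definition}

The case $|I|=1$ is the triple product property of \cite{CU03}. The definition is preserved by passing to a subfamily, by rotating $(S,T,U)$ to $(T,U,S)$, and by taking products of families in a direct product of groups.

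\begin{theorem}[\cite{CU03,CKSU05}]\label{thm:cksu}
Let $d_1,\dots,d_{k(G)}$ be the degrees of the irreducible complex representations of $G$. Every STPP family in $G$ satisfies $\sum_i v_i^{\omega/3}\le\sum_j d_j^{\omega}$.
\end{theorem}

\begin{definition}\label{def:omegaG}
The group $G$ \emph{excludes} a value $w\in[2,3]$ if some STPP family in $G$ has $\sum_i v_i^{w/3}>\sum_j d_j^w$. Let $\omega(G)$ be the infimum of the excluded values, or $3$ if there are none.
\end{definition}

Thus Theorem~\ref{thm:cksu}, applied to $G$, cannot give a bound on $\omega$ below $\omega(G)$.

\subsection{Progression-Free Sets, Quasirandomness and Expansion}

\begin{theorem}[\cite{Beh46}]\label{thm:behrend}
For every integer $L\ge1$ there is a set $B\subseteq\{0,\dots,\lceil L/2\rceil-1\}$ of size at least $L\,e^{-O(\sqrt{\log 2L})}$ in which $b_1+b_2=2b_3$ implies $b_1=b_2=b_3$.
\end{theorem}

For $G\ne1$, let $d(G)$ be the least degree of a nontrivial irreducible complex representation of $G$.

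\begin{theorem}[\cite{Gow08}]\label{thm:gowers}
If $X,Y,Z\subseteq G$ and $X\times Y\times Z$ contains no solution, then $|X||Y||Z|\le|G|^3/d(G)$.
\end{theorem}

\begin{theorem}[\cite{AG76}]\label{thm:sse}
Let $\nu$ be a distribution on $G$ whose support contains $1$ and generates $G$. There is $c>0$ such that for every $n$ and every nonempty $S\subseteq G^n$,
\[
\Pr_{y\in S,\ g\sim\nu^n}[\,gy\in S\,]\le\bigl(|S|/|G|^n\bigr)^c .
\]
\end{theorem}

This is the set form of hypercontractivity. For uniform $y\in G$ and $g\sim\nu$, the support of the pair $(y,gy)$ is a connected bipartite graph. By \cite{AG76} there is then a $q<2$ such that, for every $n$, the operator $Af(y)=\E_{g\sim\nu^n}f(gy)$ satisfies $\|Af\|_2\le\|f\|_q$. Cauchy--Schwarz gives the statement with $c=1/q-1/2$.

\section{Proof Outline}\label{sec:outline}

The proof has two stages. The \emph{subgroup stage} (Section~\ref{sec:subgroup}) is the new part and proceeds as follows.
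\begin{enumerate}
\item \textbf{Holes.} We assign a small set of holes to every subset of $H$. The number of $X$-elements that occur in solutions is at most twice the number of solutions containing a hole.
\item \textbf{Compatible blocks.} We sample an $X$-block in $G$, then a compatible $Y$-block, and then the compatible $Z$-block.
\item \textbf{$X$-uniqueness.} We count the solutions in the sampled triple that share their $X$-element with no other solution in it.
\item \textbf{Charging holes.} We count the solutions containing a hole, conditioning on one block at a time.
\end{enumerate}
The \emph{embedding stage} (Section~\ref{sec:embedding}) converts the resulting bound on matchings into a bound on $\omega(G)$. Section~\ref{sec:removal} proves the removal lemma, and Section~\ref{sec:numerical} works out the constants for symmetric and simple groups.

\section{Subgroup Stage}\label{sec:subgroup}

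Let $G$ and $H$ be groups. A random homomorphism $\psi\colon H\to G$ is \emph{invariant} if, for every $g\in G$, the homomorphism $g^{-1}\psi g\colon a\mapsto g^{-1}\psi(a)g$ has the same distribution as $\psi$. We do not require $\psi$ to be injective.

Fix $X,Y,Z\subseteq G$, and let $\T$ be the set of all solutions in $X\times Y\times Z$. The \emph{degree} of an element of $X$ is the number of members of $\T$ having it as their first entry. Degrees in $Y$ and $Z$ are defined in the same way. For $x\in X$, put
\[
Y_x:=\{y\in Y:(xy)^{-1}\in Z\}.
\]

\begin{definition}[$X$-Uniqueness]
A solution $(x,y,z)\in\T$ is \emph{$X$-unique for $\psi$} if $\psi(u)y\notin Y_x$ for all $u\in H\setminus\{1\}$.
\end{definition}

\begin{prop}\label{prop:stage}
Suppose that $\T\ne\emptyset$ and that all degrees are at most $D$. Let $\psi\colon H\to G$ be an invariant random homomorphism. Let $\rho$ be the probability that a uniform member of $\T$, chosen independently of $\psi$, is $X$-unique for $\psi$. Then for every field $\F$,
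\[
\rho\,|\T|\le2\cdot\frac{\sr_\F(H)}{|H|}\cdot D\,|G| .
\]
\end{prop}

We prove the proposition in the next four subsections, and then deduce Theorem~\ref{thm:subgroup}.

\subsection{Holes}

Fix subspaces $P_1,P_2,P_3$ satisfying \eqref{eq:vanish}, with codimensions $r_1,r_2,r_3$ that sum to $\sr_\F(H)$. For $\Omega\subseteq H$, the functions in $P_j$ supported on $\Omega$ form a subspace of $\F^\Omega$ of codimension at most $r_j$. By Gaussian elimination, there is a set
\[
R_j(\Omega)\subseteq\Omega,\qquad |R_j(\Omega)|\le r_j,
\]
such that these functions restrict onto all of $\F^{\Omega\setminus R_j(\Omega)}$. We fix one such set for every $j$ and $\Omega$, and call its elements \emph{holes}. A solution $(a,b,c)\in\Omega_1\times\Omega_2\times\Omega_3$ is \emph{broken} if $a\in R_1(\Omega_1)$, $b\in R_2(\Omega_2)$ or $c\in R_3(\Omega_3)$.

The next lemma uses functions with prescribed support as in \cite{EG17,Pet16}. It compares two expressions for a matrix obtained by flattening, a device that also appears in \cite{Gij23}.

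\begin{lemma}\label{lem:holes}
Let $\Omega_1,\Omega_2,\Omega_3\subseteq H$, and suppose that $\Omega_1\times\Omega_2\times\Omega_3$ contains exactly $\beta$ broken solutions. Then at most $2\beta$ elements of $\Omega_1$ are first entries of solutions in $\Omega_1\times\Omega_2\times\Omega_3$.
\end{lemma}

\begin{proof}
Let $(a_s,b_s,c_s)_{s=1}^{\ell}$ be a maximal list of unbroken solutions with distinct first entries. Any other first entry belongs to a broken solution, so it suffices to show that $\ell\le\beta$.

For each $h\in\Omega_j\setminus R_j(\Omega_j)$, choose $f_{j,h}\in P_j$ that is supported on $\{h\}\cup R_j(\Omega_j)$ and has $f_{j,h}(h)=1$. By \eqref{eq:vanish}, the $\ell\times\ell$ matrix with $(s,t)$ entry
\[
\sum_{abc=1}f_{1,a_s}(a)\cdot f_{2,b_t}(b)\,f_{3,c_t}(c)
\]
is zero. Only solutions in $\Omega_1\times\Omega_2\times\Omega_3$ contribute to these sums.

An unbroken solution contributes $1$ to the $(s,t)$ entry if it equals $(a_s,b_t,c_t)$, and contributes $0$ otherwise. The triple $(a_s,b_t,c_t)$ is a solution exactly when $a_s=a_t$, that is, when $s=t$. So the unbroken solutions together contribute the identity matrix. Each broken solution contributes a matrix of rank at most $1$. Since the total is zero, $\ell\le\beta$.
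\end{proof}

\subsection{Compatible Blocks}

Choose $g_1,g_2\in G$ uniformly, independently of each other and of $\psi$, and let $g_3:=(g_1g_2)^{-1}$. Define in turn
\[
\psi_1:=\psi,\qquad \psi_2:=g_1^{-1}\psi_1g_1,\qquad \psi_3:=g_2^{-1}\psi_2g_2 .
\]
Since $g_1g_2g_3=1$, we also have $\psi_1=g_3^{-1}\psi_3g_3$. The three blocks are indexed by $a,b,c\in H$:
\[
x_a:=\psi_1(a)g_1,\qquad y_b:=\psi_2(b)g_2,\qquad z_c:=\psi_3(c)g_3 .
\]

\begin{claim}\label{cl:blocks}
The following hold.
\begin{enumerate}
\item If $abc=1$, then $x_ay_bz_c=1$.
\item The distribution of $\bigl((\psi_1,g_1),(\psi_2,g_2),(\psi_3,g_3)\bigr)$ is invariant under cyclic shifts.
\item For fixed $a,b\in H$, the pair $(x_a,y_b)$ is uniform on $G^2$ and independent of $\psi_2$, and $\psi_2$ is distributed as $\psi$.
\end{enumerate}
\end{claim}

\begin{proof}
We have $g_1\psi_2(b)=\psi_1(b)g_1$ and $g_1g_2\psi_3(c)=\psi_1(c)g_1g_2$. Hence $x_ay_bz_c=\psi_1(abc)\,g_1g_2g_3=\psi_1(abc)$, which proves the first item.

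The triple $(g_1,g_2,g_3)$ is a uniform solution, and so is $(g_2,g_3,g_1)$. By invariance, $\psi_2$ has the distribution of $\psi$ conditioned on any value of $(g_1,g_2,g_3)$. It is therefore independent of this triple. The relations between the $\psi_j$ are cyclic, so the second item follows. The third follows because $(x_a,y_b)=(g_1\psi_2(a),\psi_2(b)g_2)$ is uniform conditioned on any value of $\psi_2$.
\end{proof}

We pull $X,Y,Z$ back to $H$ by setting
\[
\Omega_1:=\{a:x_a\in X\},\qquad \Omega_2:=\{b:y_b\in Y\},\qquad \Omega_3:=\{c:z_c\in Z\}.
\]
Call a solution $(a,b,c)\in H^3$ \emph{present} if it lies in $\Omega_1\times\Omega_2\times\Omega_3$. By the first item of the claim, this is equivalent to $(x_a,y_b,z_c)\in\T$. Note that $\Omega_j$ and its holes depend only on $(\psi_j,g_j)$.

\subsection{\texorpdfstring{$X$}{X}-Unique Solutions}

\begin{claim}\label{cl:unique}
The expected number of $a\in H$ that are the first entry of exactly one present solution is $|H|^2\rho\,|\T|/|G|^2$.
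\end{claim}

\begin{proof}
Fix a solution $(a,b,c)\in H^3$. The other solutions with first entry $a$ are $(a,ub,(aub)^{-1})$ for $u\ne1$. If $x_a\in X$, such a solution is present exactly when $y_{ub}=\psi_2(u)y_b$ lies in $Y_{x_a}$. So $(a,b,c)$ is the only present solution with first entry $a$ if and only if $(x_a,y_b,z_c)$ belongs to $\T$ and is $X$-unique for $\psi_2$. By the third item of Claim~\ref{cl:blocks}, this has probability $\rho|\T|/|G|^2$. Now sum over the $|H|^2$ solutions in $H^3$.
\end{proof}

\subsection{Charging Holes}

\begin{claim}\label{cl:charge}
The expected number of broken present solutions is at most $\sr_\F(H)\,|H|\,D/|G|$.
\end{claim}

\begin{proof}
Condition on $(\psi_1,g_1)$. This fixes $\psi_2$, every $x_a$, and the set $R_1(\Omega_1)$, while $g_2$ remains uniform. At most $r_1|H|$ solutions $(a,b,c)\in H^3$ have $a\in R_1(\Omega_1)$. For each of them $y_b=\psi_2(b)g_2$ is uniform on $G$, so the solution is present with probability $|Y_{x_a}|/|G|\le D/|G|$.

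Thus the expected number of present solutions whose first entry is a hole is at most $r_1|H|D/|G|$. By the second item of Claim~\ref{cl:blocks}, the same argument applies to the other two entries, with $r_2$ and $r_3$ in place of $r_1$. Adding the three bounds proves the claim.
\end{proof}

\subsection{Summary}

Taking expectations in Lemma~\ref{lem:holes} and using Claims~\ref{cl:unique} and~\ref{cl:charge}, we get
\[
\frac{|H|^2\rho\,|\T|}{|G|^2}\le\frac{2\sr_\F(H)\,|H|\,D}{|G|}.
\]
This proves Proposition~\ref{prop:stage}.

\begin{proof}[Proof of Theorem~\ref{thm:subgroup}]
Take a largest matching, and let $X,Y,Z$ be the sets of its first, second and third entries. Then $\T$ is the matching itself, and we may take $D=1$. Let $\psi$ be the inclusion of $H$, conjugated by a uniform element of $G$. It is invariant and injective. Each $Y_x$ has one element, so $\rho=1$. Proposition~\ref{prop:stage} gives $M(G)\le2[G:H]\sr_\F(H)$.

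Now suppose that $\Z_p^m\le G$. We apply this bound to $\Z_p^{mr}\le G^r$ and use Lemma~\ref{lem:slice}:
\[
M(G)^r\le M(G^r)\le6\,\gamma_p^{mr}|G|^r .
\]
Take $r$-th roots and let $r\to\infty$.
\end{proof}

\section{Embedding Stage}\label{sec:embedding}

The input to this stage is Theorem~\ref{thm:subgroup}, and the output is the following.

\begin{prop}\label{prop:embedding}
Suppose that $\Z_p^m\le G$ with $m\ge1$. Then every STPP family in $G$ satisfies $\sum_iv_i^{2/3}\le\gamma_p^m|G|$. Consequently, if $G$ excludes $w$, then
\[
1-\frac2w>\frac{m\ln(1/\gamma_p)}{\ln k(G)} .
\]
\end{prop}

The reductions below follow \cite{CU03,capsets,BCCGU17}. We give the proofs because a loss of a factor $|G|^{o(1)}$, which is harmless in most applications, could cancel our whole saving.

\subsection{From Embeddings to Matchings}

\begin{lemma}\label{lem:tomatching}
If $G$ has an STPP family of $Q$ triples in which all sets have size $L$, then $M(G)\ge QL^2e^{-O(\sqrt{\log2L})}$.
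\end{lemma}

\begin{proof}
Index the elements of the $i$-th triple as $s_{i,a},t_{i,a},u_{i,a}$ with $a\in\Z_L$, and take $B$ from Theorem~\ref{thm:behrend}. To each $(i,a,b)$ with $a\in\Z_L$ and $b\in B$, associate the solution
\[
\bigl(s_{i,a}^{-1}\,t_{i,a+b},\ \ t_{i,a+b}^{-1}\,u_{i,a+2b},\ \ u_{i,a+2b}^{-1}\,s_{i,a}\bigr).
\]
Suppose that the first entry for $(i_1,a_1,b_1)$, the second for $(i_2,a_2,b_2)$ and the third for $(i_3,a_3,b_3)$ multiply to $1$. The STPP gives $i_1=i_2=i_3$ and, modulo $L$,
\[
a_1=a_3,\qquad a_1+b_1=a_2+b_2,\qquad a_2+2b_2=a_3+2b_3 .
\]
Hence $b_1+b_2\equiv2b_3\pmod L$. Both sides lie in $[0,L)$, so they are equal. Therefore $b_1=b_2=b_3$, and then $a_1=a_2=a_3$. These $QL|B|$ solutions form a matching.
\end{proof}

\subsection{Balancing the Three Dimensions}

We prove the first assertion of Proposition~\ref{prop:embedding}. Let $V:=\sum_{i\in I}v_i^{2/3}$ and let $r$ be large. The \emph{type} $\tau$ of a sequence in $I^r$ records how often each index occurs. Let $Q_\tau$ be the number of sequences of type $\tau$, and let $L_\tau:=\prod_iv_i^{\tau_i}$. Since $V^r=\sum_\tau Q_\tau L_\tau^{2/3}$, some type has
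\[
Q_\tau L_\tau^{2/3}\ge V^r/(r+1)^{|I|}.
\]
In $G^{3r}$, take the product of $r$ copies of each of the three cyclic rotations of the family. Keep the triples whose three index sequences all have type $\tau$. This leaves $Q_\tau^3$ triples, in which every set has size $L_\tau=e^{O(r)}$. By Lemma~\ref{lem:tomatching} and Theorem~\ref{thm:subgroup},
\[
V^{3r}\,e^{-O(\sqrt r)}\le M(G^{3r})\le(\gamma_p^m|G|)^{3r},
\]
where the implied constant depends on the family but not on $r$. Letting $r\to\infty$ gives $V\le\gamma_p^m|G|$.

\subsection{Comparing with Character Degrees}

The second assertion of Proposition~\ref{prop:embedding} is the case $\sigma=\gamma_p^m$ of the next lemma.

\begin{lemma}\label{lem:classes}
Let $G\ne1$, and suppose that every STPP family in $G$ satisfies $\sum_iv_i^{2/3}\le\sigma|G|$. If $G$ excludes $w$, then $1-2/w>\ln(1/\sigma)/\ln k(G)$.
\end{lemma}

\begin{proof}
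Write $k=k(G)$. Since $w/2\ge1$ and $\sum_{j=1}^kd_j^2=|G|$, a family that excludes $w$ satisfies
\[
(\sigma|G|)^{w/2}\ge\sum_iv_i^{w/3}>\sum_jd_j^w\ge k\,(|G|/k)^{w/2}.
\]
So $\sigma^{w/2}>k^{1-w/2}$, and we take logarithms.
\end{proof}

\section{Polynomial Removal}\label{sec:removal}

We now prove Theorem~\ref{thm:removal}. Here elements have large degrees, and we need the full form of Proposition~\ref{prop:stage}. The plan of first bounding the degrees and finally taking powers is that of Fox and Lov\'asz \cite{FL17}. Throughout this section $N=|G|^n$.

\begin{claim}\label{cl:bounded}
There is $K\ge1$, depending only on $G$, with the following property. If $X,Y,Z\subseteq G^n$ have $\delta N^2>0$ solutions and all degrees are at most $\theta\delta N$, where $\theta\ge1$, then $\delta\ge(2\theta)^{-K}$.
\end{claim}

\begin{proof}
Let $m:=\lceil\ln(12\theta)/\ln(1/\gamma_p)\rceil$. Choose independent uniform elements $h_1,\dots,h_n$ of $\{h\in G:h^p=1\}$ and independent uniform linear maps $\lambda_1,\dots,\lambda_n\colon\Z_p^m\to\Z_p$. Then
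\[
\psi(u):=\bigl(h_1^{\lambda_1(u)},\dots,h_n^{\lambda_n(u)}\bigr)
\]
is an invariant random homomorphism $\Z_p^m\to G^n$. Proposition~\ref{prop:stage} and Lemma~\ref{lem:slice} give $\rho\le6\gamma_p^m\theta\le1/2$.

For each $u\ne0$, the element $\psi(u)$ has distribution $\nu^n$, where $\nu$ is the law of $h_1^e$ for a uniform $e\in\Z_p$. The support of $\nu$ contains $1$ and generates $G$. Let $c$ be the constant of Theorem~\ref{thm:sse} for $\nu$. In a uniform member $(x,y,z)$ of $\T$, the entry $y$ is uniform on $Y_x$ given $x$, and $|Y_x|\le\theta\delta N$. A union bound over $u\ne0$ gives
\[
1/2\le1-\rho\le p^m(\theta\delta)^c .
\]
Since $2\theta\ge2$, the number $2p^m$ is at most a constant power of $2\theta$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Call two solutions \emph{disjoint} if they differ in each of the three entries. Deleting the entries of a maximal family of pairwise disjoint solutions destroys all solutions. So we may assume that there are at least $\eps N$ pairwise disjoint solutions. Let $\delta N^2$ be the total number of solutions. We show that $\delta\ge\eps^{2K}$.

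Put $\eta:=1/(2K)$. Delete elements from $X,Y,Z$ so as to minimize
\[
\Phi:=\frac{\text{number of deleted elements}}{N}+\frac\eps2\,\delta_1^{\eta},
\]
where $\delta_1N^2$ is the number of remaining solutions. Deleting nothing gives $\Phi\le\eps/2$. Hence at most $\eps N/2$ elements are deleted, and $\delta_1>0$.

By concavity, deleting one more element, of remaining degree $j$, would change $\Phi$ by at most
\[
\frac1N-\frac{\eps\eta}2\,\delta_1^{\eta-1}\frac{j}{N^2}.
\]
By minimality this is nonnegative, so $j\le\theta\delta_1N$ with $\theta:=4K\delta_1^{-\eta}/\eps$. Claim~\ref{cl:bounded} now gives $\delta_1\ge(\eps/8K)^K\delta_1^{1/2}$. Therefore
\[
\delta\ge\delta_1\ge(\eps/8K)^{2K}.
\]
Finally, the sets $X^r,Y^r,Z^r\subseteq G^{nr}$ have $\delta^rN^{2r}$ solutions, of which at least $\eps^rN^r$ are pairwise disjoint. The same bound applied to them gives $\delta^r\ge(\eps^r/8K)^{2K}$. Letting $r\to\infty$ proves the theorem with $C=2K$.
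\end{proof}

\section{Numerical Results}\label{sec:numerical}

Disjoint $3$-cycles generate a subgroup $\Z_3^{\lfloor n/3\rfloor}$ of $\Alt(n)$. It remains to substitute this subgroup into the bounds above.

\paragraph{Symmetric and alternating groups.}
The conjugacy classes of $\Sym(n)$ correspond to the partitions of $n$. Their number is at most $2^{n-1}$, and also at most $e^{\pi\sqrt{2n/3}}$ \cite[Chapter 14]{Apo76}. The group $\Alt(n)$ has at most twice as many classes.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G$ contains $\Z_3^m$, where $m$ is the sum of $\lfloor n/3\rfloor$ over the factors. The quantity $\ln k(G)$ is also additive over the factors. For $n\ge1000$,
\[
\ln2+\pi\sqrt{2n/3}<0.085\,(n-2)\le3\cdot0.085\,\lfloor n/3\rfloor .
\]
Indeed, at $n=1000$ the first two expressions are below $81.9$ and above $84.8$ respectively, and the second grows faster from there on. By \eqref{eq:gamma3} and Proposition~\ref{prop:embedding}, an excluded value would satisfy $1-2/w>1/3$. This is impossible for $w\le3$, so $\omega(G)=3$.

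For $n\ge3$ we have $2^n\le32^{\lfloor n/3\rfloor}$, so $k(G)\le32^m$. An excluded value then satisfies $1-2/w>0.085/\ln32$, which implies $w>2.05$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
Theorem~\ref{thm:subgroup} gives $M(\Sym(n))\le\gamma_3^{\lfloor n/3\rfloor}n!$, and $\gamma_3^{1/3}<0.9721$.

For the lower bound, let $n'=t(t+1)/2$ be the largest triangular number not exceeding $n-2$. Then $\Sym(n')$ embeds in $\Alt(n)$, and $n=t^2/2+O(t)$. Let $\Sym(n')$ act on the triples of nonnegative integers with sum $t-1$. Cohn and Umans \cite{CU03} showed that the three subgroups preserving one coordinate have the triple product property. Each has order $L=\prod_{i=1}^ti!$. By Stirling's formula,
\[
2\ln L=t^2\ln t-\tfrac32t^2+O(t\log t),\qquad
\ln n!=t^2\ln t-\tfrac{1+\ln2}{2}\,t^2+O(t\log t).
\]
Lemma~\ref{lem:tomatching} gives $M(\Alt(n))\ge n!\,e^{-(2-\ln2+o(1))n}$, and $2/e^2>0.27$.
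\end{proof}

\paragraph{All simple groups.}
For groups of Lie type we use the quasirandomness barrier of \cite{BCGPU23}. The next lemma puts it in the form that we need for STPP families.

\begin{lemma}\label{lem:quasi}
Every STPP family in a group $G\ne1$ satisfies $\sum_iv_i^{2/3}\le(5/d(G))^{1/3}|G|$.
\end{lemma}

\begin{proof}
Let $N_1:=\sum_i|S_i||T_i|$, $N_2:=\sum_i|T_i||U_i|$ and $N_3:=\sum_i|U_i||S_i|$. The STPP implies that the map $(i,s,t)\mapsto s^{-1}t$ is injective, as are its two rotations. So each $N_j\le|G|$. By H\"older's inequality, $V:=\sum_iv_i^{2/3}$ satisfies $V^3\le N_1N_2N_3$. In particular $\sum_iv_i\le V^{3/2}\le|G|^{3/2}$.

Color each pair $(i,s)$ with $s\in S_i$ red or blue, uniformly and independently. With $s,t,u$ ranging over $S_i,T_i,U_i$ and $i$ over $I$, let
\[
X:=\{s^{-1}t:(i,s)\text{ red}\},\qquad Y:=\{t^{-1}u\},\qquad Z:=\{u^{-1}s:(i,s)\text{ blue}\}.
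\]
By the STPP, $X\times Y\times Z$ contains no solution. Also $|Y|=N_2$ and $\E\bigl[|X||Z|\bigr]=(N_1N_3-\sum_iv_i)/4$. Theorem~\ref{thm:gowers} and the bound $d(G)^2\le|G|$ give
\[
V^3\le N_1N_2N_3\le\frac{4|G|^3}{d(G)}+|G|^{5/2}\le\frac{5|G|^3}{d(G)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
We use the classification of finite simple groups. Alternating groups are covered by Theorem~\ref{thm:main}.

For simple groups of Lie type, the class number bounds of \cite{FG12} and the degree bounds of \cite{LS74} give $k(G)\le d(G)^{K_0}$ for an absolute constant $K_0$. If $d(G)\ge25$, then by Lemma~\ref{lem:quasi} we may apply Lemma~\ref{lem:classes} with $\sigma=d(G)^{-1/6}$. Every excluded value then satisfies $1-2/w>1/(6K_0)$.

By Jordan's theorem on finite linear groups, only finitely many nonabelian simple groups have $d(G)<25$. There are also only finitely many sporadic groups. Each of these remaining groups contains some $\Z_p$, and so has $\omega(G)>2$ by Proposition~\ref{prop:embedding}.
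\end{proof}

\end{document}
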